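\documentclass[onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm,cite,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Pe}{P_{\mathrm e}}
\newcommand{\Pb}{\overline{P}_{\mathrm e}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Achieving Capacity on Noisy Symmetric Channels with Algebraic Geometry Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Algebraic geometry (AG) codes are known for their minimum distance. We show that, over a large but fixed field, they also achieve the Shannon capacity of the $q$-ary symmetric channel, for every choice of divisor. Their error probability is within a constant factor of that of the best code. More generally, they attain the capacity, the dispersion and, near capacity, the reliability function of every affine-symmetric channel that is not close to an erasure channel. The only properties of the code used in the proofs are its minimum distance and its dual distance.
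\end{abstract}

\section{Introduction}

Algebraic geometry (AG) codes were introduced by Goppa in 1981~\cite{Goppa}. Soon afterwards, Tsfasman, Vl\u{a}du\c{t} and Zink used them to exceed the Gilbert--Varshamov bound over large fixed alphabets~\cite{TVZ}. Explicit towers of curves are now known over every non-prime field~\cite{GS,BBGS}, and for square fields the codes can be constructed in polynomial time~\cite{Shum}.

Their behavior under random noise is less well understood. When $q$ is large, a good minimum distance allows reliable communication close to the capacity of the $q$-ary symmetric channel~\cite{RU}. However, this leaves a gap that depends on $q$ and does not shrink with the blocklength. Reed--Muller codes have no such gap~\cite{Kudekar,RP-BMS,RP-GRM,AS}, but the proofs need a very large permutation group, and none is known for the codes on these towers. To our knowledge, it has been open whether these codes achieve capacity over a fixed field.

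We prove that they do. Following~\cite{TV}, an $[n,k]$ linear code has \emph{genus at most $g$} if its minimum distance and dual distance satisfy
\begin{equation}\label{eq:genus}
d\ge n-k+1-g,\qquad d^\perp\ge k+1-g .
\end{equation}
AG codes on a curve of genus $g$ have this property. The other terms in the statements below are defined in Sections~\ref{sec:channels} and~\ref{sec:codes}. In particular, the \emph{softness} of a channel is a number in $[0,1]$ that vanishes only for erasure channels.

\begin{theorem}\label{thm:main}
Let $0<\epsilon\le1$ and let $q\ge(12/\epsilon)^8$ be a prime power. Let $W$ be an affine-symmetric channel on $\F_q$ with capacity $C$, dispersion $V$, and softness at least $\epsilon$. Consider any sequence of $[n,k]$ linear codes over $\F_q$ with $n\to\infty$ and genus at most $\epsilon n/(4\ln q)$. Under maximum-likelihood decoding, the following hold.
\begin{enumerate}[(i)]
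\item If $k/n\to R<C$, then the block error probability decays exponentially in $n$.
\item If $V>0$ and $k=nC-z\sqrt{nV}+o(\sqrt n)$, then the block error probability converges to the optimal value $\Phi(-z)$.
\item If $V>0$, there is $R_0<C$, depending only on $W$ and $\epsilon$, with the following property. Whenever $k/n\to R\in(R_0,C)$, the error exponent equals the sphere-packing exponent $E_{\rm sp}(R)$.
\end{enumerate}
\end{theorem}

The $q$-ary symmetric channel $W_p$ admits a sharper result. Let $P^*(n,k,p)$ be the least average error probability on $W_p$ of any code, linear or not, with length $n$ and $q^k$ codewords.

\begin{theorem}\label{thm:qsc}
For each $\delta\in(0,\frac12)$, there are positive constants $c,K,q_0,n_0$ with the following properties. Let $q\ge q_0$, and consider $[n,k]$ linear codes over $\F_q$ with $n\ge n_0$, $\delta\le k/n\le1-\delta$, and genus at most $cn/\ln q$.
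\begin{enumerate}[(i)]
\item Every such code $\cC$ satisfies, for all $p\in[\delta,1-\delta]$,
\[
\Pe(\cC,W_p)\le P^*(n,k,p)+K\min\{P^*(n,k,p),\,n^{-1/2}\}.
\]
\item Every sequence of such codes with $q$ fixed, $n\to\infty$ and $k/n\to R$ has vanishing block error probability on every $W_p$ with capacity greater than $R$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:ag}
Fix $\epsilon$ and $\delta$. For every sufficiently large non-prime $q$, the AG codes on the towers of~\cite{GS,BBGS} satisfy the genus conditions of Theorems~\ref{thm:main} and~\ref{thm:qsc} at all large lengths, for every choice of divisor. Their limiting rates cover $[\delta,1-\delta]$ and a neighborhood of the capacity of every channel in Theorem~\ref{thm:main}.
\end{cor}

\begin{cor}\label{cor:any}
Let $W$ be any discrete memoryless channel, neither noiseless nor useless, whose input alphabet has prime-power size $r$. For every sufficiently large fixed $m$, cosets of suitable AG codes over $\F_{r^m}$ achieve the uniform-input mutual information of $W$, with each symbol sent in $m$ channel uses.
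\end{cor}

\begin{cor}\label{cor:quantum}
Let $\delta,c,q_0$ be as in Theorem~\ref{thm:qsc} and let $q\ge q_0$. Consider codes $\cC\supseteq\cC^\perp$ over $\F_q$ with $n\to\infty$ and genus at most $cn/(2\ln q)$, whose CSS codes have rate converging to $R<1-2\delta$. These quantum codes have vanishing failure probability on every qudit depolarizing channel whose hashing bound exceeds $R$.
\end{cor}

Dual-containing AG codes of genus $O(n/\sqrt q)$ are constructed in~\cite{ALT,St06}.

The proof of Theorem~\ref{thm:main} rewrites the union bound as a sum over sets $T$ of coordinates, weighted by the number of codewords supported in $T$. If $T$ omits fewer than $d^\perp$ coordinates, this number is exactly its average over random parity-check matrices. These sets contribute no more than the random coding bound. For the remaining sets, the number can be too large by a factor exponential in $g$.

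To absorb that factor, we split the pairwise error probability of each codeword between two Chernoff bounds, with exponents $1$ and $3/4$. The first is charged to the good sets and the second to the remaining ones. The second bound gains a factor $\theta(W)$ per coordinate. For large $q$, this factor is bounded away from one unless almost every posterior distribution is close to a point mass or close to uniform. The gain then outweighs $q^{g}$.

\subsubsection*{Comparison with prior work}
The closest earlier work is on weight spectra. Katsman and Tsfasman~\cite{KT} bounded the spectrum of a code in terms of its genus, and Vl\u{a}du\c{t}~\cite{Vladut} averaged the spectrum over divisor classes. Katsman, Tsfasman and Vl\u{a}du\c{t}~\cite{KTV} applied spectra of AG codes to the probability of decoding error. Our Theorems~\ref{thm:main} and~\ref{thm:qsc} involve no averaging over codes. For a fixed code, inserting the worst-case spectrum into the bound of Shulman and Feder~\cite{SF} costs about $g/n$ in rate. That is the loss removed here.

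M\'arquez-Corbella and Tillich~\cite{MT} attain capacity with an iterated $(U|U+V)$ construction that has AG codes as constituents. There, the approach to capacity comes from polarization. Thommesen~\cite{Thommesen} obtained random-coding performance from MDS outer codes and random inner codes, and Corollary~\ref{cor:any} is an analogue over a fixed field. List-decoding capacity is known to imply capacity on $W_p$~\cite{PSW}. The list-decoding results for AG codes~\cite{BDGZ,OnePoint}, however, need a larger field as the gap decreases.

Several of our tools are standard. The affine symmetry condition and the symmetrization by random affine maps are those used by Reeves and Pfister for generalized Reed--Muller codes~\cite{RP-GRM}. The expansion over coordinate sets goes back to Greene~\cite{Greene}. The proof of Theorem~\ref{thm:qsc} uses a union bound conditioned on the noise weight, as in Poltyrev~\cite{Poltyrev}, and an estimate in the tradition of~\cite{Sidelnikov,KT}. The main new step is the splitting argument in Lemma~\ref{lem:key}.

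\subsubsection*{Notation}
We write $[n]=\{1,\dots,n\}$ and $T^c=[n]\setminus T$. The coordinatewise product of two vectors is $\bm a\circ\bm c$. The base of $\log$ is $q$, while $\ln$ is the natural logarithm. The standard Gaussian cdf is $\Phi$, and $h_q(p)=p\log(q-1)-p\log p-(1-p)\log(1-p)$. Lemmas are proved in the appendices.

\section{Channels}\label{sec:channels}

\subsection{Finite-Input Channels}

A channel $W(y|x)$ has input $x\in\F_q$ and a finite output alphabet. Let $X$ be uniform on $\F_q$, let $Y$ be the output, and let $\psi_y$ be the posterior pmf of $X$ given $Y=y$. The information density is $\iota=\log(q\psi_Y(X))$. Its mean is the mutual information $I$, and its variance is the \emph{dispersion} $V$. We write $\iota_n$ for a sum of $n$ independent copies of $\iota$.

For $\rho\ge0$, define
\[
Z_{y,\rho}=\sum_x\psi_y(x)^{\frac1{1+\rho}},\qquad
\psi_{y,\rho}(x)=\frac{\psi_y(x)^{\frac1{1+\rho}}}{Z_{y,\rho}},\qquad
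E_0(\rho)=\rho-\log\E\big[Z_{Y,\rho}^{1+\rho}\big].
\]
This is Gallager's function for the uniform input. It is concave with $E_0(0)=0$ and $E_0'(0)=I$, and it is strictly concave if $V>0$~\cite[Thm.~5.6.3]{Gallager}. Put $E_{\rm sp}(R)=\sup_{\rho\ge0}(E_0(\rho)-\rho R)$.

For a code $\cC$ and a uniformly chosen codeword, $\Pe(\cC,W)$ is the probability that some other codeword is at least as likely as the transmitted one. It bounds the maximum-likelihood error probability for every tie-breaking rule.

\subsection{Channel Symmetry}

\begin{definition}
The channel $W$ is \emph{affine-symmetric} if, for all $a\in\F_q^*$ and $b\in\F_q$, some permutation $\pi$ of the outputs satisfies $W(\pi y\,|\,ax+b)=W(y|x)$ for all $x,y$.
\end{definition}

The basic example is $W_p$, for $0<p<1-1/q$. It replaces the input by a uniformly chosen different symbol with probability $p$, and its capacity is $1-h_q(p)$.

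For any channel, let $\Pb(\cC,W)$ be the average of $\Pe(\bm a\circ\cC+\bm b,W)$ over independent uniform vectors $\bm a\in(\F_q^*)^n$ and $\bm b\in\F_q^n$.

\begin{lemma}\label{lem:sym}
Let $W$ be affine-symmetric. Then $\Pe(\cC,W)=\Pb(\cC,W)$ for every code $\cC$. The uniform input maximizes both the mutual information and Gallager's function, so $C=I$. Also, the law of $\iota$ given $X=x$ does not depend on $x$.
\end{lemma}

\subsection{Softness}

For a pmf $\varphi$ on $\F_q$, define
\[
M(\varphi)=\max_x\varphi(x),\qquad
F(\varphi)=\frac1q\Big(\sum_x\varphi(x)^{1/2}\Big)^2,\qquad
\theta(\varphi)=\sum_x\varphi(x)^{3/2}+\frac1{\sqrt q}\Big(\sum_x\varphi(x)^{3/4}\Big)^2 .
\]
Both $M$ and $F$ are at most one. We have $M=1$ only for a point mass and $F=1$ only for the uniform pmf.

\begin{definition}
The \emph{softness} of $W$ is $\eta(W)=1-\E[\max\{M(\psi_Y),F(\psi_Y)\}]$.
\end{definition}

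Thus $\eta(W)=0$ exactly when every output either reveals the input or says nothing about it. The quantities that enter our bounds are
\[
\theta(W)=\E[\theta(\psi_Y)],\qquad
\theta_\rho(W)=\frac{\E\big[Z_{Y,\rho}^{1+\rho}\,\theta(\psi_{Y,\rho})\big]}{\E\big[Z_{Y,\rho}^{1+\rho}\big]} .
\]
The second is continuous in $\rho$, and $\theta_0(W)=\theta(W)$.

\begin{lemma}\label{lem:soft}
Every channel satisfies $\theta(W)\le1-\frac12\eta(W)+3q^{-1/8}$ and $\min\{I,1-I\}\ge\eta(W)/\ln q$.
\end{lemma}

\section{Codes}\label{sec:codes}

\subsection{Codes of Bounded Genus}

Throughout, $\cC$ is an $[n,k]$ linear code with $0<k<n$ that satisfies~\eqref{eq:genus}. For $T\subseteq[n]$, let $\cC(T)$ be the subcode of words supported in $T$. Call $T$ \emph{regular} if $|T^c|<d^\perp$, and \emph{irregular} otherwise.

\begin{lemma}\label{lem:subcode}
If $T$ is regular, then $|\cC(T)|=q^{|T|+k-n}$. If $T$ is irregular, then $|\cC(T)|-1\le q^{g}\,q^{(|T|+k-n)/2}$.
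\end{lemma}

Let $A_j$ be the number of codewords of weight $j$, and let $B_j=\binom nj(q-1)^jq^{k-n}$.

\begin{lemma}\label{lem:weights}
For every $j\ge1$, we have $A_j\le q^ge^{2n/q}B_j$. For $j\ge j_0:=n-k+g+8n/q+1$, we have $A_j\le2B_j$.
\end{lemma}

\subsection{Algebraic Geometry Codes}\label{sec:ag}

Take a smooth, projective, geometrically irreducible curve of genus $g$ over $\F_q$, with distinct rational points $P_1,\dots,P_n$. Let $G$ be a divisor supported away from these points, with $2g-2<\deg G<n$. The associated AG code is
\[
\cC=\{(f(P_1),\dots,f(P_n)):f\in L(G)\}.
\]
By the Riemann--Roch theorem~\cite[Sec.~2.2]{Stichtenoth},
\[
k=\deg G+1-g,\qquad d\ge n-\deg G,\qquad d^\perp\ge\deg G-2g+2 .
\]
Hence~\eqref{eq:genus} holds. Taking $G$ to be a multiple of one further rational point gives every dimension $k$ with $g<k<n-g$. For $\bm a\in(\F_q^*)^n$, the code $\bm a\circ\cC$ is the AG code of a linearly equivalent divisor~\cite[Prop.~2.2.14]{Stichtenoth}.

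We use two published families of curves, each with $n\to\infty$.
\begin{itemize}
\item For $q=\ell^2$, the tower of~\cite{GS} has $\liminf n/g\ge\ell-1$.
\item For $q=\ell^{2m+1}$ with $m\ge1$, the tower of~\cite{BBGS} has $\liminf n/g$ at least the harmonic mean of $\ell^m-1$ and $\ell^{m+1}-1$.
\end{itemize}
In both cases,
\begin{equation}\label{eq:tower}
\limsup g/n\le2q^{-1/3}.
\end{equation}

\section{Main Results}\label{sec:main}

\subsection{Random Coding Bounds for a Fixed Code}

The next lemma is the core of the paper.

\begin{lemma}\label{lem:key}
Let $\varphi=\varphi_1\otimes\dots\otimes\varphi_n$ be a product pmf on $\F_q^n$. Let $\bm U\sim\varphi$, and let $\bm a$ be uniform on $(\F_q^*)^n$ and independent of $\bm U$. Let $\mathcal E$ be the event that $\varphi(\bm U+\bm a\circ\bm c)\ge\varphi(\bm U)$ for some nonzero $\bm c\in\cC$. Then, for every $\tau>0$,
\[
\Pp\big[\mathcal E,\ \varphi(\bm U)\ge q^{k-n}/\tau\big]\le\tau+\sqrt\tau\,q^g\prod_{i=1}^n\theta(\varphi_i).
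\]
\end{lemma}

It yields the random coding bounds of Shannon and Gallager, each with one additional term.

\begin{lemma}\label{lem:bounds}
For every channel $W$, every $\tau>0$, and every $\rho\in(0,\frac12)$,
\begin{align}
\Pb(\cC,W)&\le\Pp[\iota_n<k-\log\tau]+\tau+\sqrt\tau\,q^g\theta(W)^n,\label{eq:shannon}\\
\Pb(\cC,W)&\le q^{\rho k-nE_0(\rho)}\Big(\frac1{1-\rho}+\frac{2\rho}{1-2\rho}\,q^g\theta_\rho(W)^n\Big).\label{eq:gallager}
\end{align}
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}

Put $\gamma=\epsilon/(4\ln q)$, so that $g\le\gamma n$. Lemma~\ref{lem:soft} and the bound on $q$ give $\theta(W)\le1-\epsilon/4$. Therefore
\begin{equation}\label{eq:criterion}
q^\gamma\,\theta(W)<1 .
\end{equation}
The rest of the proof uses only~\eqref{eq:criterion} and the symmetry of $W$. By Lemma~\ref{lem:sym}, the bounds of Lemma~\ref{lem:bounds} apply to $\Pe(\cC,W)$ itself.

By continuity, there is $\rho_0\in(0,\frac12)$ such that $q^\gamma\theta_\rho(W)<1$ for all $\rho\le\rho_0$. For each fixed $\rho\in(0,\rho_0]$, inequality~\eqref{eq:gallager} gives
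\begin{equation}\label{eq:exp}
\Pe(\cC,W)=O\big(q^{\rho k-nE_0(\rho)}\big).
\end{equation}
If $R<C=E_0'(0)$, then $E_0(\rho)>\rho R$ for small $\rho>0$. This proves (i).

For (ii), take $\tau=1/n$ in~\eqref{eq:shannon}. The last two terms vanish, and the central limit theorem gives $\limsup\Pe\le\Phi(-z)$. The matching converse is standard~\cite{PPV}. Indeed, every code with $q^k$ words has error probability at least $\Pp[\iota_n\le k-\log n]-1/n$, because the law of the information density is the same for every input word.

For (iii), set $R_0=E_0'(\rho_0)$, which is less than $C$ by strict concavity. For $R\in(R_0,C)$, the supremum defining $E_{\rm sp}(R)$ is attained at some $\rho\in(0,\rho_0)$. So~\eqref{eq:exp} attains the exponent $E_{\rm sp}(R)$. By the sphere-packing bound~\cite{SGB} and Lemma~\ref{lem:sym}, no sequence of codes has a larger exponent. \qed

\begin{remark}
Criterion~\eqref{eq:criterion} holds for much smaller fields than Theorem~\ref{thm:main} suggests. Direct expansion gives
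\[
\theta(W_p)\le\big(p^{3/2}+(1-p)^{3/2}\big)\big(1+(q-1)^{-1/2}\big)+2\big(p(1-p)\big)^{3/4}q^{-1/4}.
\]
For $q=2^{12}$ and $0.3\le p\le0.7$, this is below $0.86$. The tower of~\cite{GS} has $\limsup g/n\le1/63$, and $q^{1/63}<1.15$. So conclusions (i)--(iii) hold for its codes on all these channels.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} makes no claim about erasure channels, or about channels of softness below $12q^{-1/8}$ that violate~\eqref{eq:criterion}. Corollary~\ref{cor:any} covers those channels, but its divisor and coset are chosen by averaging. We also do not give an efficient decoder.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:qsc}}

Let $N_w=\sum_{j\le w}\binom nj(q-1)^j$ be the volume of a Hamming ball. Put $\tau_w=N_wq^{k-n}$, and let $t$ be the largest $w$ with $\tau_w\le1$. Since $N_w\ge q^w$, we have $t\le n-k\le(1-\delta)n$. For $1\le j\le t$, the sphere of radius $j$ is at least $(q-1)\delta$ times as large as the sphere of radius $j-1$. Summing over $j$ gives
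\begin{equation}\label{eq:ratio}
N_{w-1}\le\frac{N_w}{(q-1)\delta},\qquad 1\le w\le t .
\end{equation}
Let $f(w)$ be the fraction of vectors of weight $w$ that are not the unique lightest vector in their coset of $\cC$.

\begin{lemma}\label{lem:leaders}
There are $c,q_0,n_0$, depending only on $\delta$, such that every code in Theorem~\ref{thm:qsc} satisfies $f(w)\le3\sqrt{\tau_w}$ for all $w\le t$.
\end{lemma}

Let $\mu_w=\binom nwp^w(1-p)^{n-w}$. The likelihood on $W_p$ decreases with distance, so $\Pe(\cC,W_p)=\sum_w\mu_wf(w)$.

For (ii), choose $p'\in(p,1-1/q)$ with $h_q(p')<1-R$. The noise weight is at most $p'n$ with probability tending to one. For $w\le p'n$, we have $\tau_w\le q^{nh_q(p')+k-n}$, which tends to zero. Lemma~\ref{lem:leaders} then gives $\Pe\to0$.

For (i), we first recall the sphere-packing converse. Let $\lambda$ be the probability of one fixed error vector of weight $t+1$. A decoding region $D$ captures probability at most $\sum_{w\le t+1}\mu_w+\lambda(|D|-N_{t+1})$. The regions of a code with $q^k$ words have average size $q^{n-k}<N_{t+1}$. Hence
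\begin{equation}\label{eq:converse}
P^*(n,k,p)\ge\sum_{w\ge t+2}\mu_w\ge\mu_{t+2}.
\end{equation}

Now put $L=2/\delta^2$, and enlarge $n_0,q_0$ so that $\delta n\ge2$ and $(q-1)\delta\ge4L^2$. For $1\le w\le t+2$,
\[
\frac{\mu_{w-1}}{\mu_w}=\frac{w(1-p)}{(n-w+1)p}\le L .
\]
By~\eqref{eq:ratio}, we also have $\sqrt{\tau_{t-j}}\le(2L)^{-j}$. Lemma~\ref{lem:leaders} therefore gives
\[
\sum_{w\le t}\mu_wf(w)\le3\mu_t\sum_{j\ge0}2^{-j}=6\mu_t .
\]
Using $f\le1$ for the larger weights, we obtain
\[
\Pe(\cC,W_p)\le\sum_{w\ge t+2}\mu_w+\mu_{t+1}+6\mu_t\le P^*(n,k,p)+(L+6L^2)\mu_{t+2}.
\]
Finally, $\mu_{t+2}\le P^*(n,k,p)$ by~\eqref{eq:converse}, and $\mu_{t+2}=O(n^{-1/2})$ uniformly for $p\in[\delta,1-\delta]$. \qed

\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:ag}]
For large $q$, the number $2q^{-1/3}$ is smaller than each of $\epsilon/(4\ln q)$, $c/\ln q$ and $\delta$. So~\eqref{eq:tower} gives both genus conditions. By Section~\ref{sec:ag}, every limiting rate in $(2q^{-1/3},1-2q^{-1/3})$ occurs. This interval contains $[\delta,1-\delta]$. By Lemma~\ref{lem:soft}, it also contains the capacity of every channel in Theorem~\ref{thm:main}.
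\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:any}]
View the product channel $W^m$ as a channel on $\F_q$ with $q=r^m$. In base $q$, its mutual information $I$ equals that of $W$ in base $r$. The functionals $M$ and $F$ are multiplicative, so
\[
\eta(W^m)\ge1-\E[M(\psi_Y)]^m-\E[F(\psi_Y)]^m,
\]
where the expectations refer to $W$. Both are less than one, because $W$ is neither noiseless nor useless. For large $m$, the softness is thus at least $\frac12$. By Lemma~\ref{lem:soft} and~\eqref{eq:tower}, the tower codes then satisfy~\eqref{eq:criterion} for $W^m$, and they include all rates near $I$.

Inequality~\eqref{eq:gallager} requires no symmetry. With a small $\rho$, it shows that $\Pb(\cC,W^m)\to0$ at every rate below $I$. Some choice of $\bm a$ and $\bm b$ is at least as good as the average, and $\bm a\circ\cC$ is an AG code.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quantum}]
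The CSS code has rate $2k/n-1$, so $k/n\to(1+R)/2\in(\delta,1-\delta)$. Fix $\omega\in\F_{q^2}\setminus\F_q$, and identify the Pauli error $(\bm x,\bm z)$ with $\bm x+\omega\bm z$. Depolarizing noise with error probability $p$ becomes the noise of the $q^2$-ary symmetric channel. The stabilizer syndrome determines the coset of this vector modulo $\cC+\omega\cC$.

The code $\cC+\omega\cC$ is linear over $\F_{q^2}$ and has the same $n,k,d,d^\perp$ as $\cC$. Its genus is therefore at most $cn/\ln q^2$. By Theorem~\ref{thm:qsc}(ii), the error is identified with probability tending to one if $(1+R)/2<1-h_{q^2}(p)$. This is the condition $R<1-2h_{q^2}(p)$, whose right side is the hashing bound.
\end{proof}

\appendices

\section{Proofs of Results in Section~\ref{sec:channels}}

\begin{proof}[Proof of Lemma~\ref{lem:sym}]
In coordinate $i$, apply the output permutation associated with $(a_i,b_i)$. This carries the decoding problem for $\cC$ to the one for $\bm a\circ\cC+\bm b$ and preserves all likelihoods, which gives the first claim.

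The mutual information is concave in the input pmf $Q$. Gallager's sum $\sum_y(\sum_xQ(x)W(y|x)^{1/(1+\rho)})^{1+\rho}$ is convex in $Q$. Both are invariant under translations of $Q$, so the uniform pmf is optimal. The last claim follows from $\psi_{\pi y}(x+b)=\psi_y(x)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:soft}]
Fix a pmf $\varphi$, and write $M=M(\varphi)$ and $F=F(\varphi)$. Let $H=\{x:\varphi(x)>q^{-1/2}\}$ and $\alpha=\varphi(H)$. Then
\[
\sum_x\varphi(x)^{3/2}\le\alpha\sqrt M+(1-\alpha)q^{-1/4},\qquad
\sum_{x\in H}\varphi(x)^{3/4}\le\alpha q^{1/8}.
\]
By Cauchy--Schwarz,
\[
\Big(\sum_{x\notin H}\varphi(x)^{3/4}\Big)^2\le(1-\alpha)\sum_x\varphi(x)^{1/2}=(1-\alpha)\sqrt{qF}.
\]
Combining these bounds and expanding the square gives
\[
\theta(\varphi)\le\alpha\sqrt M+(1-\alpha)\sqrt F+2q^{-1/8}+q^{-1/4}\le\sqrt{\max\{M,F\}}+3q^{-1/8}.
\]
Now take $\varphi=\psi_Y$, use $\sqrt u\le(1+u)/2$, and average. This proves the first claim.

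In nats, the entropy of $\varphi$ is at least $-\ln M\ge1-M$. By Jensen's inequality, its divergence from the uniform pmf is at least $-\ln F\ge1-F$. For $\varphi=\psi_Y$, the expectations of these two quantities are $(1-I)\ln q$ and $I\ln q$. This proves the second claim.
\end{proof}

\section{Proofs of Results in Section~\ref{sec:codes}}

\begin{proof}[Proof of Lemma~\ref{lem:subcode}]
The projection of $\cC$ onto any set of fewer than $d^\perp$ coordinates is surjective. For regular $T$, this gives $\dim\cC(T)=k-|T^c|=|T|+k-n$.

Let $T$ be irregular with $\cC(T)\ne\{0\}$. The words of $\cC(T)$ vanish on a fixed set of $d^\perp-1$ coordinates, so $\dim\cC(T)\le k-d^\perp+1\le g$. The Singleton bound gives $\dim\cC(T)\le|T|-d+1\le g+|T|+k-n$. The claim is the average of these two inequalities.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
By the Singleton bound, a set of size $j$ supports at most $q^{g+j+k-n}$ nonzero codewords. Hence $A_j\le q^g(1-1/q)^{-j}B_j\le q^ge^{2n/q}B_j$.

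Now let $j\ge j_0$. Choose an even integer $m\ge0$ with $8n/q\le m+1\le8n/q+2$. Then $n-j+m\le k-g<d^\perp$. Fix $T$ with $|T|=j$. The subcode $\cC(T)$ has $q^{j+k-n}$ words, and any $m$ coordinates in $T$ of a uniform word of $\cC(T)$ are independent and uniform.

Apply Bonferroni's inequalities, first to this word and then to $j$ independent uniform symbols. The probability that the word has no zero in $T$ is at most
\[
\sum_{i=0}^m(-1)^i\binom jiq^{-i}\le\Big(1-\frac1q\Big)^j+\binom j{m+1}q^{-m-1}.
\]
The last term is at most
\[
\Big(\frac{en}{q(m+1)}\Big)^{m+1}\le(e/8)^{m+1}\le e^{-8n/q}\le\Big(1-\frac1q\Big)^j .
\]
So at most $2(q-1)^jq^{k-n}$ codewords have support exactly $T$. Summing over $T$ gives $A_j\le2B_j$.
\end{proof}

\section{Proofs of Results in Section~\ref{sec:main}}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Put $\nu=q^{k-n}/\tau$. For nonzero $\bm c\in\cC$, let
\[
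P(\bm c)=\Pp\big[\varphi(\bm U+\bm a\circ\bm c)\ge\varphi(\bm U)\ge\nu\big].
\]
It suffices to bound $\sum_{\bm c\ne0}P(\bm c)$.

\emph{Two Chernoff bounds.} Let $s\in\{1,\frac34\}$. If $\varphi(\bm u')\ge\varphi(\bm u)\ge\nu$, then $\varphi(\bm u)\le\nu^{1-2s}\varphi(\bm u)^s\varphi(\bm u')^s$. Define
\[
\alpha_i(s)=\sum_x\varphi_i(x)^{2s},\qquad
\beta_i(s)=\frac1{q-1}\Big[\Big(\sum_x\varphi_i(x)^s\Big)^2-\alpha_i(s)\Big].
\]
Let $S=\supp\bm c$. For $i\in S$, the symbol $a_ic_i$ is uniform on $\F_q^*$. Summing over $\bm u$ and averaging over $\bm a$ therefore gives
\begin{equation}\label{eq:chernoff}
P(\bm c)\le Q_s(\bm c):=\nu^{1-2s}\prod_{i\in S}\beta_i(s)\prod_{i\notin S}\alpha_i(s).
\end{equation}

Abbreviate $(\alpha_i,\beta_i)=(\alpha_i(1),\beta_i(1))$ and $(\alpha_i',\beta_i')=(\alpha_i(\frac34),\beta_i(\frac34))$, and set $\chi_i=\beta_i/\alpha_i$. We need three facts:
\begin{equation}\label{eq:facts}
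0\le\chi_i\le1,\qquad \alpha_i'+\sqrt q\,\beta_i'\le\theta(\varphi_i),\qquad \alpha_i'\chi_i\le\beta_i' .
\end{equation}
Cauchy--Schwarz gives $(\sum_x\varphi_i(x)^s)^2\le q\alpha_i(s)$. Hence
\[
0\le\beta_i(s)\le\frac1q\Big(\sum_x\varphi_i(x)^s\Big)^2\le\alpha_i(s),
\]
which proves the first two facts. For the third, the function $\kappa(s)=\ln\sum_x\varphi_i(x)^s$ is convex for $s>0$. Thus $2\kappa(s)-\kappa(2s)$ is nonincreasing, and so is
\[
\frac{\beta_i(s)}{\alpha_i(s)}=\frac{e^{2\kappa(s)-\kappa(2s)}-1}{q-1}.
\]

\emph{Splitting each codeword.} Form a random set $\bm T\supseteq S$ by adding each $i\notin S$ independently with probability $\chi_i$. For $T\supseteq S$,
\[
\Pp[\bm T=T]=\prod_{i\in T\setminus S}\chi_i\prod_{i\notin T}(1-\chi_i).
\]
Let $r(\bm c)$ be the probability that $\bm T$ is irregular. Both bounds in~\eqref{eq:chernoff} are valid, so
\begin{equation}\label{eq:split}
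P(\bm c)\le(1-r(\bm c))\,Q_1(\bm c)+r(\bm c)\,Q_{3/4}(\bm c).
\end{equation}

\emph{Regular sets.} Since $\alpha_i\chi_i=\beta_i$, every $T\supseteq S$ satisfies
\[
\Pp[\bm T=T]\,Q_1(\bm c)=\nu^{-1}\prod_{i\in T}\beta_i\prod_{i\notin T}(\alpha_i-\beta_i).
\]
The right side is nonnegative and does not depend on $\bm c$. Exchange the sums over $\bm c$ and $T$, apply Lemma~\ref{lem:subcode}, and then extend the sum to all $T$. This gives
\begin{align*}
\sum_{\bm c\ne0}(1-r(\bm c))\,Q_1(\bm c)
&\le\nu^{-1}\sum_{T\subseteq[n]}q^{|T|+k-n}\prod_{i\in T}\beta_i\prod_{i\notin T}(\alpha_i-\beta_i)\\
&=\tau\prod_{i=1}^n\big(\alpha_i+(q-1)\beta_i\big)=\tau,
\end{align*}
because $\alpha_i+(q-1)\beta_i=(\sum_x\varphi_i(x))^2=1$.

\emph{Irregular sets.} By~\eqref{eq:facts}, every $T\supseteq S$ satisfies
\[
\Pp[\bm T=T]\,Q_{3/4}(\bm c)\le\nu^{-1/2}\prod_{i\in T}\beta_i'\prod_{i\notin T}\alpha_i' .
\]
The same exchange of sums, with the second part of Lemma~\ref{lem:subcode}, gives
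\begin{align*}
\sum_{\bm c\ne0}r(\bm c)\,Q_{3/4}(\bm c)
&\le\nu^{-1/2}\sum_{T\subseteq[n]}q^{g}q^{(|T|+k-n)/2}\prod_{i\in T}\beta_i'\prod_{i\notin T}\alpha_i'\\
&=\sqrt\tau\,q^g\prod_{i=1}^n\big(\alpha_i'+\sqrt q\,\beta_i'\big)\le\sqrt\tau\,q^g\prod_{i=1}^n\theta(\varphi_i).
\end{align*}
Summing~\eqref{eq:split} over $\bm c\ne0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bounds}]
Because $\bm b$ is uniform, the transmitted word $\bm X$ is uniform on $\F_q^n$ and independent of $\bm a$. Given the output $\bm y$, it has the law $\psi=\psi_{y_1}\otimes\dots\otimes\psi_{y_n}$ and remains independent of $\bm a$. The competing codewords are $\bm X+\bm a\circ\bm c$ with $\bm c\in\cC\setminus\{0\}$. So the error event is the event $\mathcal E$ of Lemma~\ref{lem:key} with $\varphi=\psi$.

The condition $\psi(\bm X)\ge q^{k-n}/\tau$ is equivalent to $\iota_n\ge k-\log\tau$. The outputs are i.i.d., so averaging Lemma~\ref{lem:key} over them gives~\eqref{eq:shannon}.

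For~\eqref{eq:gallager}, fix $\bm y$ and set
\[
\varphi=\bigotimes_i\psi_{y_i,\rho},\qquad Z=\prod_iZ_{y_i,\rho},\qquad \Theta=q^g\prod_i\theta(\psi_{y_i,\rho}).
\]
Then $\psi=(Z\varphi)^{1+\rho}$, so $\psi$ and $\varphi$ rank all words in the same order. Let $\bm U\sim\varphi$ and $\Lambda=q^{k-n}/\varphi(\bm U)$. Changing measure, the conditional error probability equals
\[
Z^{1+\rho}\,\E[\varphi(\bm U)^\rho\bm 1_{\mathcal E}]=Z^{1+\rho}q^{\rho(k-n)}\,\E[\Lambda^{-\rho}\bm 1_{\mathcal E}].
\]
We have $\Lambda^{-\rho}\le1+\int_0^1\rho\tau^{-\rho-1}\bm 1_{\{\Lambda\le\tau\}}\,d\tau$. Lemma~\ref{lem:key} therefore gives
\[
\E[\Lambda^{-\rho}\bm 1_{\mathcal E}]\le1+\int_0^1\rho\tau^{-\rho-1}\big(\tau+\Theta\sqrt\tau\big)\,d\tau=\frac1{1-\rho}+\frac{2\rho\,\Theta}{1-2\rho}.
\]
Averaging over $\bm y$ and using the definitions of $E_0$ and $\theta_\rho$ proves~\eqref{eq:gallager}.
\end{proof}

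\begin{proof}[Proof of Lemma~\ref{lem:leaders}]
Put $\xi=\delta^2/16$ and $c=\xi^2/2$. Below, ``large'' means larger than a bound depending only on $\delta$.

Fix $w\le t$. For a vector $\bm v$ of weight $j$, let $\pi_j$ be the probability that $\wt(\bm e+\bm v)\le w$ when $\bm e$ is uniform among vectors of weight $w$. By symmetry, it depends only on $j$. The union bound gives $f(w)\le\sum_{j\ge1}A_j\pi_j$.

Let $\bm e'$ be uniform on the ball of radius $w$ and independent of $\bm e$. Counting pairs $(\bm e,\bm e')$ at distance $j$ shows that
\[
B_j\pi_j=\tau_w\,\Pp[\wt(\bm e-\bm e')=j].
\]
For large $q$, we have $q^ge^{2n/q}\le e^{2cn}$. Lemma~\ref{lem:weights} then gives
\begin{equation}\label{eq:light}
f(w)\le2\tau_w+e^{2cn}\,\tau_w\,\Pp[\wt(\bm e-\bm e')<j_0].
\end{equation}
Since $\tau_w\le1$, it suffices to show that the last term is at most $\sqrt{\tau_w}$. This is immediate if $\tau_w\le e^{-4cn}$.

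Otherwise $\tau_w>e^{-n}$, and $N_w\le2^nq^w$ gives $w\ge n-k-2n/\ln q$. For large $q$ and $n$, it follows that
\[
\delta n/2\le w\le(1-\delta)n,\qquad j_0\le w+\xi n .
\]
Let $D$ be the number of positions where $e_i=0$ and $e_i'\ne0$. Let $J$ be the number where $e_i=e_i'\ne0$. Then $\wt(\bm e-\bm e')=w+D-J$. For large $q$, we have three estimates.
\begin{itemize}
\item By~\eqref{eq:ratio}, $\Pp[\wt(\bm e')\le w-\xi n]\le((q-1)\delta)^{-\xi n}\le e^{-2\xi^2n}$.
\item Condition on $\wt(\bm e')=w'$, where $w'>w-\xi n\ge\delta n/4$. Then $D$ is hypergeometric with mean $w'(n-w)/n\ge4\xi n$. Hoeffding's inequality~\cite{Hoeffding} gives $\Pp[D\le3\xi n]\le e^{-2\xi^2n}$.
\item Given the two supports, $J$ is binomial with at most $n$ trials and mean at most $n/(q-1)\le\xi n$. Hence $\Pp[J\ge2\xi n]\le e^{-2\xi^2n}$.
\end{itemize}
Outside these three events, $\wt(\bm e-\bm e')>w+\xi n\ge j_0$. So the probability in~\eqref{eq:light} is at most $3e^{-2\xi^2n}$, which is at most $e^{-2cn}$ for large $n$. The last term of~\eqref{eq:light} is then at most $\tau_w\le\sqrt{\tau_w}$.
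\end{proof}

\end{document}
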